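\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\etal}{{\em et al.}\ }

\title{Almost-Polynomial Hardness of Capacitated Network Design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An instance of the {\em capacitated} survivable network design problem (Cap-SNDP) is a multi-graph with a cost and a capacity on each edge, together with pairwise minimum-cut requirements that must be met as cheaply as possible. Reductions from Label Cover exclude an approximation ratio of $2^{\log^{1-\delta}n}$, provided that NP has no quasi-polynomial time algorithms. To our knowledge, only polylogarithmic ratios have been excluded under $P\ne NP$.

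We show that Cap-SNDP is NP-hard to approximate within $n^{c/\log\log n}$, for a constant $c>0$. This holds in undirected graphs, for a single pair $(s,t)$, and with only two edge capacities. If NP has no subexponential time algorithms, the factor grows to $n^{c/\log\log\log n}$. In directed graphs, the bounds survive even when an algorithm may buy almost polynomially many copies of each edge.

No comparable NP-hardness is known for Label Cover, and our reduction does not pass through it. Instead, we use conservation of flow to compose low-degree tests recursively, with no loss in soundness from one level to the next.
\end{abstract}

\section{Introduction}

This paper is about the approximability of the {\em capacitated} survivable network design problem (Cap-SNDP). We are given an $n$-vertex multi-graph in which edge $e$ has cost $c(e)$ and integer capacity $u(e)$, and a requirement $R_{ij}$ for each pair of vertices. A set of edges is feasible if it can carry $R_{ij}$ units of flow from $i$ to $j$, for each pair separately, and we seek a feasible set of least cost. In the {\em single pair} problem only one requirement $R_{st}$ is positive. This case is also known as fixed-charge, or minimum edge-cost, flow. With unit capacities the single pair problem is solved exactly by a minimum-cost flow, and the general undirected problem has a $2$-approximation \cite{Jain}.

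Arbitrary capacities are much harder to handle. The algorithms of Goemans \etal \cite{GG} and Carr \etal \cite{CFLP} have ratios that can be linear in the number of edges. Chakrabarty, Chekuri, Khanna and Korula \cite{CCKK} gave logarithmic approximations for global connectivity, and for the variant in which edges may be bought repeatedly. They identified the single pair problem, already with capacities $1$ and $U$, as the central obstacle. In directed graphs this problem is at least as hard as Label Cover \cite{EKS,CCKK}. For undirected graphs, Hajiaghayi \etal \cite{HKKN} proved polylogarithmic hardness, and Chakrabarty, Krishnaswamy, Li and Narayanan \cite{CKLN} then proved Label Cover hardness as well. As a result, no ratio of $2^{\log^{1-\delta}n}$ is achievable, for any $\delta>0$, unless $NP\subseteq DTIME(n^{\mathrm{polylog}\,n})$.

These reductions can give no more than is known for Label Cover itself. Under $P\neq NP$, the best published factor that we know of is $(\log n)^C$ for every constant $C$ \cite{MR,DS}. Polynomial factors would follow from the Projection Games Conjecture \cite{Mos}, which is open. Several questions thus remain. How close to polynomial is the approximability of Cap-SNDP, if we assume only $P\ne NP$? Must an answer wait for progress on Label Cover? And, as asked in \cite{CCKK}, does the problem become easy if a few copies of each edge may be bought?

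\subsection{Our Results}

Our main result is that the single pair problem is NP-hard to approximate within an almost-polynomial factor.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that single pair Cap-SNDP, in undirected or in directed graphs, has no polynomial-time $n^{c/\log\log n}$-approximation unless $P=NP$. This holds even if every edge has either cost $0$ and capacity $1$, or cost $1$ and capacity $U$, where $U\le 2n$.
\end{theorem}

The factor exceeds $2^{\log^{1-\delta}n}$ for every $\delta>0$, so the theorem improves both the factor and the assumption in \cite{EKS,CCKK,CKLN}. Running the same reduction for longer gives a larger factor.

\begin{theorem}\label{thm:subexp}
There is a constant $c>0$ such that the instances described in Theorem~\ref{thm:main} have no polynomial-time $n^{c/\log\log\log n}$-approximation unless $NP\subseteq\bigcap_{\delta>0}DTIME(2^{n^\delta})$.
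\end{theorem}

In particular, this bound holds under the Exponential Time Hypothesis (ETH). We do not obtain a fixed polynomial factor $n^c$; see Section~\ref{sec:conclusions}.

\paragraph{Allowing a Few Copies:}
If any number of copies of an edge may be bought, the single pair problem has a $2$-approximation even in directed graphs \cite{CCKK}. Call an algorithm an {\em $(\alpha,\beta)$-approximation} if it buys at most $\beta$ copies of each edge and pays at most $\alpha$ times the optimum of the problem without copies.

\begin{theorem}\label{thm:copies}
There is a constant $c>0$ such that single pair Cap-SNDP in directed graphs has no polynomial-time $(\alpha,\beta)$-approximation with $\alpha\beta\le n^{c/\log\log n}$ unless $P=NP$.
\end{theorem}

The reason that flows take us beyond Label Cover is as follows. Probabilistically checkable proofs (PCPs) of very small error are built by composing low-degree tests. After a composition, a label has to pass two kinds of checks: it must agree with its own inner proof, and with the outer proof. In Label Cover, a solution can buy one label for each kind of check. The known remedies bundle many labels into one, which makes the alphabet exponential in the inverse of the error \cite{MR,DH}. In a flow network, the first check can be placed on the arcs entering a label and the second on the arcs leaving it. Flow gets through only if the same label passes both.

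Flows bring a difficulty of their own. Nothing limits the total flow through the different labels of one position, so a solution can concentrate its flow in a small part of the network and buy many labels there. We deal with this by giving each recursive test a private copy with a single entry, and by measuring its error relative to the amount spent inside it. This notion of soundness passes through the recursion with no loss at all.

\medskip\noindent{\bf Related Work:}
Our algebraic tools come from the PCP literature. We use low-degree extensions and curves through query points \cite{AS98,ALMSS}, and the low-degree test of Arora and Sudan \cite{AS03} (see also \cite{RS,HKSS}). Lowering a degree by substituting new variables for powers of old ones, and doing so recursively, follows Dinur \etal \cite{DFKRS,DKRS}. A recursion of depth $\log\log n$ is also behind the $n^{c/\log\log n}$ hardness of the closest vector problem \cite{DKRS}, and behind the PCPs of \cite{DHK}, which make $(\log\log n)^{O(1)}$ queries. What is new here is the composition by flows and its analysis. The step from directed to undirected graphs uses a known transformation for maximum flow \cite{Lin,Madry}.

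The single pair problem also inherits hardness from Densest $k$-Subgraph. For that problem, Manurangsi \cite{Man} excluded a ratio of $n^{1/(\log\log n)^{C}}$ for some constant $C$ under ETH, and every ratio $n^{o(1)}$ under the stronger Gap-ETH. Theorem~\ref{thm:main} matches or exceeds the first bound assuming only $P\ne NP$. The second bound is larger than ours but needs a stronger assumption. Finally, undirected buy-at-bulk network design, which has no hard capacities, behaves quite differently and has polylogarithmic approximations; see \cite{GH} for recent bounds.

\section{Testing Polynomials with Flows}\label{sec:testers}

In this section we construct the main gadget, a network that can deliver flow cheaply only to the graph of a low-degree polynomial. Informally, a table of field elements is represented by one purchasable vertex for each position and each possible value. An honest solution buys one value per position, while a dishonest one buys a list. To test a univariate polynomial of degree $d$, we rewrite it as a bivariate polynomial of degree about $2\sqrt d$ and test its restrictions to lines recursively. Each level multiplies the size by a fixed power of the field size, and about $\log\log d$ levels are needed.

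\subsection{Hub Networks and Testers}

Logarithms are to base $2$, and degree means total degree. A function $f$ {\em meets} a set of pairs $\Lambda$ in $j$ points if exactly $j$ pairs $(x,f(x))$ belong to $\Lambda$. We need a standard counting bound and a list version of the low-degree test. Both are proved in Appendix~\ref{app:proofs}, the second from the theorem of \cite{AS03}.

\begin{lemma}\label{lem:count}
Let $S$ be a finite set, let $\ell,\beta>0$, and let $\Lambda\subseteq S\times\F$ have size at most $\ell|S|$. Consider a family of functions from $S$ to $\F$, any two of which agree on at most $\beta^2|S|/(2\ell)$ points. At most $2\ell/\beta$ of them meet $\Lambda$ in $\beta|S|$ or more points.
\end{lemma}

\begin{lemma}\label{lem:ldt}
There is an absolute integer constant $c_1\ge1$ with the following property. Let $2\le m\le B$ and $1\le e\le B$ be integers, and let $\F$ be a prime field of size $q\ge B^{c_1}$. Let $I\subseteq\F^m\times\F$ contain at most $B$ pairs $(x,v)$ for each $x$. Then there is a set $\cP$ of at most $B^{c_1}$ polynomials on $\F^m$, of degree at most $e$, such that all but a $1/B$ fraction of the pairs $(a,b)\in\F^m\times\F^m$ satisfy the following. If $g$ has degree at most $e$ and $(a+zb,g(z))\in I$ for at least $q/B$ values of $z$, then $g(z)=P(a+zb)$ identically for some $P\in\cP$.
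\end{lemma}

Let $A$ be a sufficiently large integer; it will be roughly the hardness factor. Set
\[
B=A^{13},\qquad K=B^{c_1},\qquad q=\text{a prime in }[K^5,2K^5],\qquad \tau=\lfloor q/3\rfloor .
\]
Thus $q=A^{O(1)}$. Identify $\F=\F_q$ with $\{0,\dots,q-1\}$, and fix disjoint sets $T,T'\subseteq\F\setminus\{0,\dots,A-1\}$, each of size $\tau$. Throughout this section $2\le m\le A$, $1\le k\le A$ and $1\le d\le A^6$. These choices ensure that $d^2+2\le B$ and
\begin{equation}\label{eq:params}
d^2+k+1\le k(d^2+2)<\frac{\tau}{2A^3K^2},\qquad
\frac{K^3(d^2+2)}{q}\le\frac1A,\qquad
\frac{\tau}{2A^4}\ge\frac qB .
\end{equation}

\begin{definition}
A {\em hub network} is a directed acyclic graph whose arcs have positive, possibly infinite, capacities, and in which some vertices, the {\em hubs}, have positive costs. For a set $X$ of hubs, $c(X)$ is its total cost. An {\em $X$-path} is a directed path all of whose hubs lie in $X$, and an {\em $X$-flow} is a flow along $X$-paths that respects the capacities. To {\em scale} a network by $w$ is to multiply all its costs and capacities by $w$.
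\end{definition}

An arc has infinite capacity unless we say otherwise.

\begin{definition}\label{def:tester}
A {\em $d$-tester of price $D$} is a hub network with an {\em entry} hub of cost $1$ and no incoming arcs, and with non-hub {\em outputs} $(z,y)\in T\times\F$ that have no outgoing arcs, satisfying two conditions.
\begin{enumerate}
\item[(a)] For every polynomial $f$ of degree less than $d$, there are a set $X$ with $c(X)\le D$ and an $X$-flow from the entry that delivers $1/\tau$ to $(z,f(z))$ for each $z\in T$.
\item[(b)] Suppose every polynomial of degree at most $d^2$ meets $\Lambda\subseteq T\times\F$ in fewer than $\tau/A$ points. Then for every $X$, one can delete arcs of total capacity at most $4c(X)/A$ so that no $X$-path leads from the entry to $\Lambda$.
\end{enumerate}
\end{definition}

Condition (b) places no limit on the size of $X$ or $\Lambda$, and it is preserved by scaling. Both facts are used in the recursion.

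\subsection{Reading a Polynomial along Curves}

Fix a $d$-tester $\cT$ of price $D$. Let $\Omega$ be an indexed family of tuples $\omega=(\omega_0,\dots,\omega_{k-1})$ of points of $\F^m$, and let each $\omega$ have a set $Y_\omega\subseteq\F^k$ of allowed answers. Write $P(\omega)=(P(\omega_0),\dots,P(\omega_{k-1}))$. Our first network, the {\em hop}, takes flow from the graph of a polynomial $P$ to the pairs $(\omega,P(\omega))$.

Let $Z(z)=\prod_{i=0}^{k-1}(z-i)$, and let $L_\omega:\F\to\F^m$ be the polynomial map of degree less than $k$ with $L_\omega(i)=\omega_i$ for $0\le i<k$. For $b\in\F^m$, the {\em curve} $(\omega,b)$ is the map
\[
\gamma_{\omega,b}(z)=L_\omega(z)+Z(z)\,b .
\]
For $k=1$ this is the line $\omega+zb$. Put $w=1/(|\Omega|q^m\tau)$, so that there are $1/(\tau w)$ curves. The hop for $\Omega$ has {\em inputs} $(x,v)\in\F^m\times\F$ and {\em outputs} $(\omega,y)$ with $y\in Y_\omega$. For each curve $(\omega,b)$ it has the following further parts.
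\begin{itemize}
\item For $y\in Y_\omega$, $z\in T$ and $a\in\F$, there is a {\em curve hub} $(\omega,b,y,z,a)$ of cost $w$, with an arc to the output $(\omega,y)$.
\item For $z_0\in T'$ and $v\in\F$, there is a non-hub vertex $(\omega,b,z_0,v)$, called a {\em gate}. Its only incoming arc, a {\em gate arc}, comes from the input $(\gamma_{\omega,b}(z_0),v)$ and has capacity $w$.
\item For each gate $(\omega,b,z_0,v)$ and each $y\in Y_\omega$, there is a private copy of $\cT$ scaled by $w$, with an arc from the gate to its entry. Let $J$ be the polynomial of degree at most $k$ with $J(z_0)=v$ and $J(i)=y_i$ for $0\le i<k$. Each output $(z,a')$ of the copy has an arc to the curve hub
\[
\bigl(\omega,\,b,\,y,\,z,\;J(z)+Z(z)(z-z_0)\,a'\bigr).
\]
\end{itemize}
For $z_0\in T'$ we have $Z(z_0)\neq0$, so $b\mapsto\gamma_{\omega,b}(z_0)$ is a bijection. Hence every input has exactly $\tau$ gate arcs for each $\omega$, and these have total capacity $q^{-m}/|\Omega|$.

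\begin{lemma}\label{lem:hopyes}
Suppose $k\cdot\deg P<d$ and $P(\omega)\in Y_\omega$ for all $\omega$. Then the hop has a set $X$ with $c(X)\le D+1$ and an $X$-flow that takes $q^{-m}$ from each input $(x,P(x))$ and delivers $1/|\Omega|$ to each output $(\omega,P(\omega))$.
\end{lemma}

\begin{proof}
Fix a curve, and let $g=P\circ\gamma_{\omega,b}$ and $y=P(\omega)$. For each $z_0\in T'$, send $w$ units through the gate $(\omega,b,z_0,g(z_0))$ into its copy for $y$. The polynomial $g-J$ vanishes at $0,\dots,k-1$ and at $z_0$. So $g=J+Z(z)(z-z_0)g'$ for some $g'$ of degree less than $d$. Apply condition (a) to $g'$ in this copy. It delivers $w/\tau$ to each curve hub $(\omega,b,y,z,g(z))$, $z\in T$. Buy these $\tau$ hubs and pass their flow to $(\omega,y)$. Each curve carries $\tau w$ units and costs at most $\tau w(D+1)$. Summing over the curves proves the lemma.
\end{proof}

\begin{lemma}\label{lem:hopno}
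Let $1\le\ell\le K$, and let $I$ be a set of inputs with at most $\ell$ pairs $(x,v)$ for each $x$. For every set $X$ of hubs of the hop, one can delete arcs of total capacity at most $(4c(X)+1)/A$ so that the following holds. For each remaining $X$-path that goes from $I$ through a gate $(\omega,b,z_0,v)$ to an output $(\omega,y)$, there is a polynomial $g$ of degree at most $d^2+k+1$ such that
\begin{enumerate}
\item[(i)] $g(z_0)=v$ and $g(i)=y_i$ for $0\le i<k$; and
\item[(ii)] $(\gamma_{\omega,b}(z),g(z))\in I$ for at least $\tau/(2A^3\ell)$ values $z\in T'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We delete arcs in three steps.

{\em Step 1.} Call a curve {\em heavy} if $X$ contains more than $A\ell\tau$ of its curve hubs, and {\em light} otherwise. Delete all gate arcs from $I$ to the gates of heavy curves. A curve has at most $\ell\tau$ such arcs, each of capacity $w$. So the capacity deleted is at most $1/A$ times the cost of the curve hubs in $X$.

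For a light curve, let $\Lambda_{\omega,b}$ be the set of pairs $(z,a)$ such that $(\omega,b,y,z,a)\in X$ for some $y$. Let $G_{\omega,b}$ be the set of polynomials of degree at most $d^2+k+1$ that meet $\Lambda_{\omega,b}$ in at least $\tau/A$ points. We have $|\Lambda_{\omega,b}|\le A\ell\tau$, so Lemma~\ref{lem:count} and \eqref{eq:params} give $|G_{\omega,b}|\le2A^2\ell$.

{\em Step 2.} Consider a copy of $\cT$ on a light curve, belonging to the gate $(\omega,b,z_0,v)$ and the answer $y$. Let $\Lambda'$ be the set of its outputs whose curve hubs lie in $X$. An $X$-path to an output of the hop can leave the copy only through $\Lambda'$. If $\Lambda'$ satisfies the hypothesis of condition (b), delete the arcs that (b) provides. Over all copies, this deletes at most $4/A$ times the cost of the hubs of $X$ inside the copies.

If $\Lambda'$ does not satisfy the hypothesis, some $g'$ of degree at most $d^2$ meets $\Lambda'$ in at least $\tau/A$ points. Then $g=J+Z(z)(z-z_0)g'$ belongs to $G_{\omega,b}$ and satisfies (i). Thus every remaining path has a polynomial $g\in G_{\omega,b}$ satisfying (i).

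{\em Step 3.} For each light curve, and each $g\in G_{\omega,b}$ that violates (ii), delete all gate arcs from $I$ to gates of the form $(\omega,b,z_0,g(z_0))$. There are fewer than $\tau/(2A^3\ell)$ of them for each such $g$. We therefore delete at most $\tau w/A$ capacity per curve, and at most $1/A$ in all. If the polynomial of a path violated (ii), the gate arc of that path has now been deleted.

Steps 1 and 2 are charged to disjoint parts of $X$, which gives the stated bound.
\end{proof}

\medskip
We next put two hops in series. The first performs a low-degree test, and the second reads the values at $\omega$. The {\em reader} for $\Omega$ is the following network.
\begin{itemize}
\item There is an entry hub of cost $1$. For each $x\in\F^m$, it has an arc of capacity $q^{-m}$ to a non-hub vertex $x$.
\item There are two {\em layers} of hubs. Each layer has a hub $(x,v)$ of cost $q^{-m}$ for every $(x,v)\in\F^m\times\F$. The vertex $x$ has arcs to all first-layer hubs $(x,v)$.
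\item The {\em first hop} is the hop for the family of all single points of $\F^m$, with all answers allowed. Its inputs are the first-layer hubs and its outputs are the second-layer hubs.
\item The {\em second hop} is the hop for $\Omega$. Its inputs are the second-layer hubs and its outputs are the outputs of the reader.
\end{itemize}
The hubs of the two layers are not counted as hubs of either hop.

\begin{lemma}\label{lem:readyes}
Suppose $k\cdot\deg P<d$ and $P(\omega)\in Y_\omega$ for all $\omega$. Then the reader has a set $X$ with $c(X)\le2D+5$ and an $X$-flow from the entry that delivers $1/|\Omega|$ to each output $(\omega,P(\omega))$.
\end{lemma}

\begin{proof}
Buy the entry and the graph of $P$ in both layers, at cost $3$, and apply Lemma~\ref{lem:hopyes} to both hops.
\end{proof}

\begin{lemma}\label{lem:readno}
Let $X$ be a set of hubs of the reader that contains the entry, and let $X_2$ be its part in the second layer. There are a set $\cP$ of at most $K$ polynomials of degree at most $d^2+2$, and a set of arcs of total capacity at most
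\[
\frac{4\,(c(X)-c(X_2))-1}{A},
\]
with the following property. After these arcs are deleted, for every $X$-path from the entry through a second-layer hub $(x,v)$ to an output $(\omega,y)$, some $P\in\cP$ has $P(x)=v$ and $P(\omega)=y$.
\end{lemma}

\begin{proof}
Delete the arc from the entry to $x$ whenever $X$ contains more than $A$ first-layer hubs $(x,v)$. The capacity deleted is at most $1/A$ times the cost of $X$ in the first layer. Let $I_1$ be the set of first-layer hubs that are still reachable by $X$-paths. It has at most $A$ pairs for each $x$.

Apply Lemma~\ref{lem:hopno} to the first hop, with $I=I_1$ and $\ell=A$. Apply Lemma~\ref{lem:ldt} to $I_1$, with $e=d^2+2$, to obtain $\cP$. Delete all gate arcs from $I_1$ to the exceptional lines of Lemma~\ref{lem:ldt}. These lines form at most a $1/B$ fraction of all lines, and each has at most $A\tau$ such arcs, so this deletes capacity at most $A/B\le1/A$.

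Consider a remaining path that reaches the second-layer hub $(x,v)$ by way of the line $x+zb$. Its polynomial $g$ from Lemma~\ref{lem:hopno} has degree at most $d^2+2$ and satisfies $g(0)=v$. It agrees with $I_1$ at $\tau/(2A^4)\ge q/B$ or more points of the line. The line is not exceptional, so $v=P(x)$ for some $P\in\cP$. Hence every reachable second-layer hub lies in the union $I_2$ of the graphs of the members of $\cP$.

Now apply Lemma~\ref{lem:hopno} to the second hop, with $I=I_2$ and $\ell=K$. Consider a remaining path, with gate $(\omega,b,z_0,v)$ and polynomial $g$. By (ii), there is a single $P\in\cP$ such that $g$ and $P\circ\gamma_{\omega,b}$ agree on at least $\tau/(2A^3K^2)$ points. Both have degree at most $k(d^2+2)$, so by \eqref{eq:params} they are equal. Then (i) gives $P(x)=v$ and $P(\omega)=y$.

The deleted capacity consists of three additive terms of at most $1/A$, and at most $4/A$ times the cost of $X$ outside the entry and the second layer. The total is at most $3/A+4(c(X)-1-c(X_2))/A$, as claimed.
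\end{proof}

\subsection{The Recursion and Analysis}

Let $d_0=16$ and $d_{j+1}=(d_j/2)^2$, so that $d_j=4\cdot4^{2^j}$.

\begin{lemma}\label{lem:tester}
For every $j\ge0$ with $d_j\le A^6$, one can construct in time $q^{O(j+1)}$ a $d_j$-tester $\cT_j$ of price $7\cdot2^j-5$. Its costs and finite capacities are at most $1$, and are integer multiples of $1/(q^{4j}\tau^{2j+1})$.
\end{lemma}

\begin{proof}
The tester $\cT_0$ has one hub of cost $1$ for every polynomial $f$ of degree less than $16$. This hub has an arc from the entry, and an arc of capacity $1/\tau$ to each output $(z,f(z))$. Condition (a) holds with price $2$. For (b), delete the arcs from each hub $f\in X$ into $\Lambda$. By hypothesis they have capacity less than $1/A$ for each $f$.

For the inductive step, write $d=d_j$ and $h=d/2$. Let $\cT_{j+1}$ be the reader built from $\cT_j$ with $m=2$ and $k=1$, for the family of points $(z,z^h)$ indexed by $z\in T$, with all answers allowed. Its outputs are the pairs $(z,y)\in T\times\F$. It consists of $q^{O(1)}$ scaled copies of $\cT_j$ and $q^{O(1)}$ other vertices and arcs. The new costs, capacities and scaling factors are multiples of $1/(q^4\tau^2)$. This gives the bounds on the time and the denominators.

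{\em Condition (a).} Let $f$ have degree less than $d_{j+1}=h^2$. Replace each monomial $z^{i+hi'}$, where $0\le i,i'<h$, by $x_1^ix_2^{i'}$. This gives a polynomial $P$ of degree at most $2h-2<d$ with $f(z)=P(z,z^h)$. Lemma~\ref{lem:readyes} supplies the flow, at price $2(7\cdot2^j-5)+5=7\cdot2^{j+1}-5$.

{\em Condition (b).} Let $\Lambda$ satisfy the hypothesis of (b) for $d_{j+1}$. We may assume that $X$ contains the entry, since otherwise nothing need be deleted. Apply Lemma~\ref{lem:readno}. For $P\in\cP$, the polynomial $f_P(z)=P(z,z^h)$ has degree at most
\[
h(d^2+2)\le d^3\le d^4/16=d_{j+1}^2 .
\]
It therefore meets $\Lambda$ in fewer than $\tau/A$ points. We delete two more sets of gate arcs of the second hop.

First, call $x\in\F^2$ a {\em collision} if two distinct members of $\cP$ agree at $x$. By the Schwartz--Zippel lemma, at most a $K^2(d^2+2)/q$ fraction of the points are collisions. For each collision $x$ and each $P\in\cP$, delete all gate arcs leaving $(x,P(x))$. The gate arcs leaving one hub have total capacity $q^{-2}$. So we delete at most $K^3(d^2+2)/q\le1/A$.

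Second, consider a hub $(x,v)\in X_2$ such that exactly one $P\in\cP$ has $P(x)=v$. Delete its gate arcs for those indices $z\in T$ with $(z,f_P(z))\in\Lambda$. These are less than a $1/A$ fraction of its gate arcs, so their capacity is less than $1/A$ times the cost of the hub. In all we delete at most $c(X_2)/A$.

Together with Lemma~\ref{lem:readno}, the capacity deleted is at most $4c(X)/A$. Suppose an $X$-path from the entry to some $(z,y)\in\Lambda$ remains, and let $(x,v)$ be its second-layer hub. Some $P\in\cP$ has $P(x)=v$ and $f_P(z)=y$. By the first deletion $x$ is not a collision, so $P$ is the only member of $\cP$ through $(x,v)$. But then the second deletion removed the gate arc used by the path, a contradiction.
\end{proof}

\section{Single-Pair Cap-SNDP}

In this section we prove Theorems~\ref{thm:main}, \ref{thm:subexp} and~\ref{thm:copies}. We first treat directed graphs, and then show how to remove the directions without changing the optimum.

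\subsection{Hardness of Approximation in Directed Graphs}

We start from the PCP theorem, with its error reduced by repeating the verifier along an expander walk.

\begin{theorem}[\cite{AS98,ALMSS,IZ}]\label{thm:pcp}
Given a 3SAT formula $\varphi$ of size $\nu$ and an integer $\kappa\ge1$, one can compute in time $\mathrm{poly}(\nu,2^\kappa)$ an integer $M$ with $2\le M\le\nu^{O(1)}$, an indexed family $\Omega$ of $k$-tuples over $[M]$ with $k=O(\kappa)$, and sets $Y_\omega\subseteq\{0,1\}^k$, such that the following hold. If $\varphi$ is satisfiable, some $\pi:[M]\to\{0,1\}$ has $\pi(\omega)\in Y_\omega$ for all $\omega$. Otherwise, every $\pi$ has $\pi(\omega)\in Y_\omega$ for at most a $2^{-\kappa}$ fraction of the $\omega$.
\end{theorem}

Let $\nu$ be sufficiently large, and let $A$ be an integer with $\log^3\nu\le A\le2^\nu$. Apply Theorem~\ref{thm:pcp} with $\kappa=\lceil\log(AK)\rceil$. Then $k=O(\log A)$, and so $k\le A$. Set
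\[
h=\min\{A,M\},\qquad m=\max\{2,\lceil\log M/\log h\rceil\}.
\]
We have $m=O(\log\nu)$, so $m\le A$, and $q^m\le(\nu A)^{O(1)}$. Identify $[M]$ with a subset of $\{0,\dots,h-1\}^m\subseteq\F^m$. Let $r$ be the least index with $d_r\ge kmh$. Since $kmh\le A^3$, we have $d_r\le A^6$. Since $kmh\le\nu^{O(1)}$, we have $2^r=O(\log\nu)$.

Let $N$ be the reader for $\Omega$ and the sets $Y_\omega$, built from $\cT_r$. Add a source $s$ with an arc to the entry, and a sink $t$ with an arc of capacity $1/|\Omega|$ from every output. All costs and finite capacities of $N$ are at most $1$, and are multiples of $1/R$, where
\[
R=|\Omega|\,q^{2m+4r}\,\tau^{2r+2}.
\]

We obtain a directed Cap-SNDP instance $G$ from $N$ as follows.
\begin{itemize}
\item Replace each hub $p$ by a directed path from $p^-$ to $p^+$, made of $R\,c(p)$ arcs of cost $1$ and capacity $U=2R$. The arcs that entered $p$ now enter $p^-$, and those that left $p$ now leave $p^+$.
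\item Replace each arc of $N$ of capacity $u$ by $R\min\{u,1\}$ parallel {\em free} arcs, of cost $0$ and capacity $1$.
\end{itemize}
The requirement from $s$ to $t$ is $R$. The entry hub alone becomes a path of $R$ arcs, so $U\le2n$. We have $|\Omega|\,2^k\le(\nu A)^{O(1)}$ and $r=O(\log\log\nu)$. By Lemma~\ref{lem:tester}, both the size of $G$ and the time to construct it are at most
\begin{equation}\label{eq:size}
\nu^{O(1)}A^{O(\log\log\nu)},
\end{equation}
where the hidden constants are absolute. The next two lemmas treat satisfiable and unsatisfiable formulas.

\begin{lemma}\label{lem:yes}
If $\varphi$ is satisfiable, then $G$ has a feasible solution of cost $O(R\log\nu)$.
\end{lemma}

\begin{proof}
Extend the assignment $\pi$ of Theorem~\ref{thm:pcp} to a polynomial $P$ on $\F^m$ of degree less than $h$ in each variable. Then $k\cdot\deg P<kmh\le d_r$, and $P(\omega)\in Y_\omega$ for all $\omega$. Lemma~\ref{lem:readyes} gives a set $X$ of cost $O(2^r)=O(\log\nu)$ and an $X$-flow of value $1$ from $s$ to $t$. As $N$ is acyclic, no arc or vertex carries more than $1$. Buy all free arcs and the paths of the hubs in $X$, and multiply the flow by $R$.
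\end{proof}

\begin{lemma}\label{lem:no}
If $\varphi$ is unsatisfiable, then any solution for $G$ that meets the requirement with at most $\beta$ copies of each arc has cost at least $AR/(4\beta)$.
\end{lemma}

\begin{proof}
Let the solution have cost $C$, and let $X$ be the set of hubs whose paths it buys completely. Then $c(X)\le C/R$, and $X$ contains the entry. Apply Lemma~\ref{lem:readno} to obtain $\cP$ and a set of deleted arcs.

For $P\in\cP$, let $\pi_P$ equal $P$ at those points of $[M]$ where $P$ is $0$ or $1$, and equal $0$ elsewhere. If $P(\omega)\in Y_\omega$, then $\pi_P(\omega)\in Y_\omega$. By Theorem~\ref{thm:pcp}, this happens for at most a $1/(AK)$ fraction of the $\omega$. For every $P\in\cP$ and every such $\omega$, also delete the arc from $(\omega,P(\omega))$ to $t$. These arcs have total capacity at most $1/A$.

By Lemma~\ref{lem:readno}, no $X$-path from $s$ to $t$ remains, and the capacity deleted is at most $4c(X)/A$. The corresponding free arcs separate $s$ from $t$ in the solution. Counting copies, their capacity is at most $\beta R\cdot4c(X)/A\le4\beta C/A$. This must be at least $R$.
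\end{proof}

\medskip\noindent{\bf Proof of Theorem~\ref{thm:copies}, and of Theorems~\ref{thm:main} and~\ref{thm:subexp} in directed graphs:}
Suppose we have an $(\alpha,\beta)$-approximation with $\alpha\beta\le\sqrt A$ on $G$. If $\varphi$ is satisfiable, it returns a solution whose cost $C$ satisfies $\beta C=O(\sqrt A\,R\log\nu)$. This is less than $AR/4$ for large $\nu$, because $A\ge\log^3\nu$. If $\varphi$ is unsatisfiable, no such solution exists, by Lemma~\ref{lem:no}. So the algorithm decides satisfiability, and it remains to choose $A$.

Take $A=\lceil\nu^{1/\log\log\nu}\rceil$. By \eqref{eq:size}, the reduction runs in polynomial time, and $n\le\nu^{c_2}$ for a constant $c_2\ge1$. The function $n^{c/\log\log n}$ is increasing for large $n$, so it is at most $\nu^{cc_2/\log\log\nu}\le\sqrt A$ when $c=1/(2c_2)$. This proves Theorem~\ref{thm:copies}. The case $\beta=1$ is the directed case of Theorem~\ref{thm:main}.

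Next, fix $0<\delta<1$ and take $A=2^{\lceil\nu^\delta\rceil}$. For large $\nu$, both $n$ and the time of the reduction are at most $n_0=2^{c_3\nu^\delta\log\log\nu}$, where $c_3$ does not depend on $\delta$. Also $\log\log\log n_0\ge\frac12\log\log\nu$ for large $\nu$. With $c=1/(4c_3)$, we get
\[
n^{c/\log\log\log n}\le n_0^{c/\log\log\log n_0}\le2^{2cc_3\nu^\delta}\le\sqrt A .
\]
A polynomial-time algorithm with this ratio thus decides 3SAT in time $n_0^{O(1)}\le 2^{\nu^{2\delta}}$. As $\delta$ is arbitrary, Theorem~\ref{thm:subexp} follows for directed graphs. \hfill$\Box$

\subsection{Hardness of Approximation in Undirected Graphs}

Let $E_0$ be the set of free arcs of $G$, and let $W=|E_0|$. Define an undirected instance $G'$ on the same vertices. Each arc of cost $1$ becomes an edge with the same cost and capacity. Following \cite{Lin,Madry}, each free arc $(x,y)$ becomes the three edges $xy$, $sy$ and $xt$, each of cost $0$ and capacity $1$. The requirement between $s$ and $t$ is $W+2R$. In either instance we may assume that everything of cost $0$ is bought, so a solution is a set $F$ of unit-cost edges.

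\begin{lemma}\label{lem:undirected}
A set $F$ is feasible for $G'$ if and only if it is feasible for $G$.
\end{lemma}

\begin{proof}
Let $S$ be a vertex set containing $s$ but not $t$, and let $(x,y)\in E_0$. If $x\in S$ and $y\notin S$, all three of its edges cross $S$. In each of the other three cases, exactly one crosses. The capacity of the cut $S$ in the solution for $G'$ is therefore
\[
W+2\,|\delta^+_{E_0}(S)|+2R\,|\delta_F(S)|,
\]
where $\delta^+_{E_0}(S)$ is the set of free arcs leaving $S$, and $\delta_F(S)$ is the set of edges of $F$ with exactly one end in $S$. So $F$ is feasible for $G'$ exactly when $|\delta^+_{E_0}(S)|+R\,|\delta_F(S)|\ge R$ for every such $S$. By the max-flow min-cut theorem, this says that $R$ units can be sent from $s$ to $t$ using $E_0$ and both orientations of $F$, where each orientation has capacity $R$.

The path of a hub $p$ can be entered only at $p^-$ and left only at $p^+$. Hence no simple path from $s$ to $t$ uses an edge of $F$ backwards. Capacity beyond $R$ is never needed for a flow of value $R$. The condition above is thus the same as feasibility for $G$.
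\end{proof}

The instances $G$ and $G'$ have the same vertices, the same two types of edges and the same optimum, and $G'$ has at most three times as many edges as $G$. This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:subexp}.

\section{Conclusions}\label{sec:conclusions}

We have shown that Cap-SNDP is NP-hard to approximate within an almost-polynomial factor, already for one pair and two capacities. The obvious next question is whether it is NP-hard within $n^c$ for a fixed $c>0$. Our reduction falls short of this for one reason: each of the roughly $\log\log n$ levels of the recursion multiplies the size by $A^{O(1)}$. A reader of size $(\nu A)^{O(1)}$ with the same guarantees would give polynomial hardness. We do not know whether one exists.

Our step to undirected graphs adds a large amount to the requirement, so it does not tolerate extra copies of edges, and Theorem~\ref{thm:copies} is limited to directed graphs. It would also be interesting to find other problems, at present known only to be as hard as Label Cover, whose constraints allow the same kind of composition.

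\appendix
\section{Omitted Proofs}\label{app:proofs}

\subsection{Proof of Lemma~\ref{lem:count}}

Suppose that $j=\lfloor2\ell/\beta\rfloor+1$ of the functions each meet $\Lambda$ in at least $\beta|S|$ points. By inclusion--exclusion,
\[
|\Lambda|\ge j\beta|S|-\binom j2\frac{\beta^2|S|}{2\ell}
= j\beta|S|\Bigl(1-\frac{(j-1)\beta}{4\ell}\Bigr)\ge\frac{j\beta|S|}{2}>\ell|S|,
\]
a contradiction. \hfill$\Box$

\subsection{Proof of Lemma~\ref{lem:ldt}}

For $f:\F^m\to\F$ and a line, consider the largest fraction of the points of the line on which $f$ agrees with a univariate polynomial of degree at most $e$. The {\em line agreement} of $f$ is the average of this fraction over all lines. We use the following weak form of the Arora--Sudan theorem; sharper bounds appear in \cite{HKSS}.

\begin{theorem}[\cite{AS03}]\label{thm:as}
There is an absolute constant $c_0\geq 1$ with the following property. Let $m\ge2$, $e\ge1$ and $0<\varepsilon\le1/2$, and let $\F$ be a prime field of size $q\ge(me/\varepsilon)^{c_0}$. If $f:\F^m\to\F$ has line agreement at least $\varepsilon$, then some polynomial of degree at most $e$ agrees with $f$ on at least an $\varepsilon^{c_0}$ fraction of $\F^m$.
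\end{theorem}

The passage to lists is a standard argument, which we give in the form we need. Put $\varepsilon=1/(4B^4)$ and $\eta=\varepsilon^{c_0}$. Since $B\ge2$ and $m,e\le B$, a large enough absolute constant $c_1$ ensures that $4B/\eta\le B^{c_1}$, and that $q\ge B^{c_1}$ implies
\[
q\ge\Bigl(\frac{me}{\varepsilon}\Bigr)^{c_0},\qquad
\frac{e+1}{q}\le\frac{\eta^2}{8},\qquad
\frac{4Be}{\eta}\le\frac{q}{2B},\qquad
q^{-m}\le\frac1{2B^2}.
\]

Choose functions $f_1,\dots,f_B:\F^m\to\F$ whose graphs cover $I$. Let $\cP$ consist of all polynomials of degree at most $e$ that agree with some $f_i$ on at least an $\eta/2$ fraction of $\F^m$. Two distinct polynomials of degree at most $e$ agree on at most an $e/q$ fraction of the points. Lemma~\ref{lem:count}, applied to the graph of each $f_i$, gives $|\cP|\le4B/\eta$. Define
\[
U_i=\{x\in\F^m: f_i(x)\ne P(x)\text{ for all }P\in\cP\}.
\]

Suppose that more than a $1/B$ fraction of the pairs $(a,b)$ have a polynomial $g$ that violates the conclusion of the lemma. For such a pair, $g(z)$ differs as a polynomial from each $P(a+zb)$ with $P\in\cP$. So at most $|\cP|e\le q/(2B)$ of its agreements with $I$ lie on the graphs of $\cP$. It follows that for some $i$ there are at least $q/(2B^2)$ values of $z$ with $a+zb\in U_i$ and $g(z)=f_i(a+zb)$. One index $i$ serves more than a $1/B^2$ fraction of all pairs. After discarding the pairs with $b=0$, it serves at least a $1/(2B^2)$ fraction of all lines.

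Define $f(x)=f_i(x)$ for $x\in U_i$, and $f(x)=x_1^{e+1}$ otherwise. The line agreement of $f$ is at least $1/(4B^4)=\varepsilon$. By Theorem~\ref{thm:as}, some $P$ of degree at most $e$ agrees with $f$ on at least an $\eta$ fraction of $\F^m$. It agrees with $x_1^{e+1}$ on at most an $(e+1)/q\le\eta/2$ fraction. Hence $P$ agrees with $f_i$ on a subset of $U_i$ that makes up at least an $\eta/2$ fraction of $\F^m$. This puts $P$ in $\cP$, contradicting the definition of $U_i$. \hfill$\Box$

\end{document}
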